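# The range of the higher Chevalley restriction theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Chevalley restriction theorem for $d$ commuting elements holds for every quasi-split symmetric pair if and only if $d\le 2$. The positive half is deduced from the realization of $T^*(G/K)$ on the twisted affine Grassmannian. The negative half disproves a conjecture of Chen and Ngô: for every simple Lie algebra outside types $A$ and $C$, the invariant ring of the scheme of commuting $5$-tuples is not reduced. In type $G_2$ this happens already for triples.

**Contents.** 1. Introduction. 2. Commuting schemes. 3. Twisted affine Grassmannians and commuting pairs. 4. Abelian ideals and commuting tuples.

## 1. Introduction

### 1.1. Main results

Let $G$ be a complex adjoint semisimple group with an involution $\theta$. Let $K=G^\theta$, $X=G/K$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $\mathfrak a\subset\mathfrak p$ be a Cartan subspace and $W$ the little Weyl group. The commuting scheme $\mathfrak C^d_{\mathfrak p}\subset\mathfrak p^d$ is defined by the equations $[x_i,x_j]=0$. It contains $\mathfrak a^d$, so there is a restriction map
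$$\mathrm{res}_d:\mathbb C[\mathfrak C^d_{\mathfrak p}]^K\to\mathbb C[\mathfrak a^d]^W .$$
Its kernel is the nilradical, because every closed orbit meets $\mathfrak a^d$. For $d=1$ it is the isomorphism of Chevalley.

The basic example is the group case $(\mathfrak g\oplus\mathfrak g,\mathfrak g)$, which is quasi-split. Here we get the scheme $\mathfrak C^d_{\mathfrak g}$ of commuting tuples in $\mathfrak g$ and the map $\mathbb C[\mathfrak C^d_{\mathfrak g}]^G\to\mathbb C[\mathfrak t^d]^W$. This map is surjective, with nilpotent kernel [J, H]. In their study of the Hitchin morphism for varieties of dimension $d$, Chen and Ngô [CN1] conjectured that it is an isomorphism for all $\mathfrak g$ and $d$.

The conjecture is known in type $A$ [V, D], in type $C$ [CN2], and for $d=2$ in all types [LNY]. A proof for the orthogonal groups was published in [SXX]. Outside the group case, $\mathfrak C^2_{\mathfrak p}$ is reduced for split pairs [P], and classical pairs are studied in [NP].

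Our first result determines the range of the restriction theorem.

**Theorem 1.1.** *The map $\mathrm{res}_d$ is an isomorphism for every quasi-split symmetric pair if and only if $d\le 2$.*

It follows from the next two theorems, together with [LNY] for the factors of group type. Let
$$\mathcal Z=\{(gK,\xi)\in X\times\mathfrak p : \mathrm{Ad}_g^{-1}\xi\in\mathfrak p\}$$
be the scheme-theoretic zero fiber of the moment map for $K$ acting on $T^*X$. For quasi-split $\theta$, the centralizer $T$ of $\mathfrak a$ is a maximal torus, and we put $T_X=T/T^\theta\subset X$.

**Theorem 1.2.** *Let $G$ be simple and $\theta$ quasi-split.*

*(1) Restriction gives an isomorphism $\mathbb C[\mathcal Z]^K\cong\mathbb C[T_X\times\mathfrak a]^W$.*

*(2) The map $\mathrm{res}_2$ is an isomorphism.*

Theorem 1.2 is restated in Theorem 3.3. Its proof is built on the main idea of Chen's paper [C]. Using pointwise purity [G] and the norm map between regular centralizers, [C] realizes the covariants $(\mathbb C[\mathfrak p]\otimes V)^K$ by restricting intersection complexes to a twisted affine Grassmannian.

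We observe that the Schubert strata then filter the covariants, and that different strata are orthogonal under the tensor product which computes $\mathbb C[\mathcal Z]^K$. This bounds the number of generators of that ring over $\mathbb C[\mathfrak a]^W$ and leaves no room for nilpotents. The orthogonality argument is the usual one for standard modules in highest weight categories. A decomposition indexed by dominant weights is also central in [LNY].

For a simple Lie algebra not of type $A$ or $C$, put
$$d(\mathfrak g)=\begin{cases}3&\text{in type }G_2,\\ 4&\text{in types }B_n\ (n\ge3),\ F_4,\\ 5&\text{in types }D_n\ (n\ge4),\ E_6,\ E_7,\ E_8.\end{cases}$$

**Theorem 1.3.** *(1) If $d\ge d(\mathfrak g)$, the ring $\mathbb C[\mathfrak C^d_{\mathfrak g}]^G$ is not reduced. Hence the Chen–Ngô conjecture holds for a simple Lie algebra and all $d$ if and only if the Lie algebra has type $A$ or $C$.*

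*(2) In types $G_2$, $B_3$, $D_4$, the Gram determinant $\det\big((x_i,x_j)\big)$ of $\operatorname{rk}\mathfrak g+1$ commuting elements is a nonzero nilpotent.*

Theorem 1.3 is the combination of Proposition 4.3, Corollary 4.4 and Proposition 4.5. Its proof is elementary and does not use the theorem of [C]. Schubert cells enter it in their Lie-algebraic form, as abelian ideals of a Borel subalgebra.

The main step is to trade many even variables for two odd ones. The resulting algebra was introduced by Cachazo, Douglas, Seiberg and Witten [CDSW] and studied in [Wi, EK, Ku, CF]. The nonvanishing that we need is a special case of their results, and the approach through abelian ideals is that of [EK]. Chang and Lin [CL] found that a super analogue of the restriction theorem fails for $\mathfrak{so}_7$. What is new here is the conclusion for ordinary commuting schemes.

For $SO_n$ with $n\ge7$, Theorem 1.3 contradicts the characteristic zero theorem of [SXX]. We have not located the faulty step there. We therefore prove the nonvanishing directly, by a count that can be checked by hand. We do not decide the cases $3\le d<d(\mathfrak g)$.

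### 1.2. Examples

(1) For $G_2$ the answer is complete: $\mathrm{res}_d$ is an isomorphism exactly for $d\le2$. Section 4.4 gives a second, independent proof of the failure for $d=3$.

(2) Theorem 1.2 covers the quasi-split pair $(E_6,\ SL_6\times SL_2/\text{center})$, which is neither split nor classical.

(3) The quasi-split hypothesis is needed: $\mathrm{res}_2$ is not injective for $(F_4,Spin_9)$. See Section 4.4.

### 1.3. Spectral data and character schemes

In [CN1] the conjecture is formulated as the existence of a spectral data morphism $[\mathfrak C^d_{\mathfrak g}/G]\to\mathfrak t^d/\!/W$ lifting the map to $\mathfrak C^d_{\mathfrak g}/\!/G$. Such a lift would force $\mathrm{res}_d$ to be injective, so none exists for $d\ge d(\mathfrak g)$.

In the same range, the character scheme $\mathrm{Hom}(\mathbb Z^d,G)/\!/G$ is not reduced (Corollary 4.4). In particular this holds for the $G_2$-character scheme of the three-torus.

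### 1.4. Organization

Section 2 collects general facts about commuting schemes. In Section 3 we construct the Schubert filtration on covariants and prove Theorem 1.2. In Section 4 we prove Theorem 1.3 and discuss two variants.

## 2. Commuting schemes

### 2.1. Polarization

The bracket gives a map $\mathfrak k^*\to\Lambda^2\mathfrak p^*$. Put
$$\mathsf E=\Lambda\mathfrak p^*/(\mathfrak k^*),\qquad \mathsf B=\mathsf E\otimes\mathsf E ,$$
where the tensor product is taken with the sign rule.

Let $\psi,\psi'\in\mathsf B\otimes\mathfrak p$ be the two tautological odd elements. They satisfy $[\psi,\psi]=[\psi',\psi']=0$. Choose a basis $x_a$ of $\mathfrak k$ with dual basis $x^a$, and write $[\psi,\psi']=\sum_aZ^a\otimes x_a$.

Let $\Gamma\supset K$ be a reductive group of automorphisms of the pair. Consider the bigraded algebra
$$\mathsf A=\big(\mathsf B/(Z^a)_a\big)^\Gamma .$$
We write $\mathbb S_\pi$ for the Schur functor of a partition $\pi$, and $\pi'$ for the transposed partition.

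**Lemma 2.1.** *Suppose that $\dim\mathsf A^{k,k}>\dim\mathsf A^{k+1,k-1}$ for some $k>\dim\mathfrak a$. Then $\mathrm{res}_d$ is not injective for any $d\ge k$.*

*Proof.* Let $Q_n$ be the quotient of $(\mathfrak p^*)^{\otimes n}$ by the span of the $S_n$-translates of the image of $\mathfrak k^*\otimes(\mathfrak p^*)^{\otimes(n-2)}$. The degree $n$ parts of $\mathbb C[\mathfrak C^d_{\mathfrak p}]$ and of $\mathsf B/(Z^a)_a$ are, respectively,
$$\big(Q_n\otimes(\mathbb C^d)^{\otimes n}\big)_{S_n},\qquad \big(Q_n\otimes\mathrm{sgn}\otimes(\mathbb C^2)^{\otimes n}\big)_{S_n}.$$
Let $m_\pi$ be the multiplicity in $Q_n^\Gamma$ of the irreducible $S_n$-module indexed by $\pi$. Schur–Weyl duality gives
$$\mathbb C[\mathfrak C^d_{\mathfrak p}]^\Gamma=\bigoplus_\pi\mathbb S_\pi(\mathbb C^d)^{\oplus m_\pi},\qquad \mathsf A=\bigoplus_\pi\mathbb S_{\pi'}(\mathbb C^2)^{\oplus m_\pi}.\tag{2.1}$$

Take $\pi=(2^k)$, so that $\pi'=(k,k)$. The second formula gives
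$$m_\pi=\dim\mathsf A^{k,k}-\dim\mathsf A^{k+1,k-1}>0.$$
For $d\ge k$, the nonzero module $\mathbb S_\pi(\mathbb C^d)$ therefore occurs in $\mathbb C[\mathfrak C^d_{\mathfrak p}]^K$. By Cauchy's formula, only partitions with at most $\dim\mathfrak a$ rows occur in $\mathbb C[\mathfrak a^d]$. Since $\mathrm{res}_d$ is $GL_d$-equivariant, it kills this module. ∎

### 2.2. Levi subalgebras

**Lemma 2.2.** *Let $L\subset G$ be a Levi subgroup and $\mathfrak l'=[\mathfrak l,\mathfrak l]$. If $\mathfrak C^d_{\mathfrak l'}/\!/L$ is not reduced, then neither is $\mathfrak C^d_{\mathfrak g}/\!/G$.*

*Proof.* Let $\mathfrak l^\circ\subset\mathfrak l$ be the open set where $\operatorname{ad}x$ is invertible on $\mathfrak g/\mathfrak l$. By Luna's fundamental lemma [L], the map $\mathfrak l^\circ/\!/L\to\mathfrak g/\!/G$ is étale and
$$G\times^L\mathfrak l^\circ\cong\mathfrak g\times_{\mathfrak g/\!/G}\mathfrak l^\circ/\!/L .$$

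If $x_1\in\mathfrak l^\circ$, the equations $[x_1,x_j]=0$ force $x_j\in\mathfrak l$ scheme-theoretically. So the base change of $\mathfrak C^d_{\mathfrak g}$ along this étale map, through the coordinate $x_1$, is $G\times^LU$. Here $U\subset\mathfrak C^d_{\mathfrak l}$ is the open subscheme where $x_1\in\mathfrak l^\circ$. Hence $U/\!/L\to\mathfrak C^d_{\mathfrak g}/\!/G$ is étale.

We have $\mathfrak C^d_{\mathfrak l}=\mathfrak z(\mathfrak l)^d\times\mathfrak C^d_{\mathfrak l'}$. The non-reduced locus of $\mathfrak C^d_{\mathfrak l'}/\!/L$ is closed and conical, so it contains the origin. Thus $U/\!/L$ is not reduced at $(z,0,\dots,0)$ for generic $z\in\mathfrak z(\mathfrak l)$. ∎

### 2.3. Completions

**Lemma 2.3.** *Let a reductive group $H$ act on an affine scheme $Y$ of finite type, fixing a point with maximal ideal $\mathfrak m$. The completion of $\mathbb C[Y]^H$ at this point is $\varprojlim(\mathbb C[Y]/\mathfrak m^n)^H$.*

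*Proof.* We must show that the filtrations $\mathfrak m^n\cap\mathbb C[Y]^H$ and $(\mathfrak m^H)^n$ are cofinal. For the origin of a representation this follows from finite generation of the graded ring of invariants. In general, embed $Y$ equivariantly in a representation, sending the point to the origin. Both filtrations are then images of the corresponding filtrations for the representation. ∎

## 3. Twisted affine Grassmannians and commuting pairs

In this section $G$ is simple and $\theta$ is quasi-split. We identify $\mathfrak g$ with $\mathfrak g^*$.

### 3.1. Reminder on the twisted affine Grassmannian

By [C, Section 2.1 and Lemma 2.1], there is a pinned automorphism $\theta_0$ with $\theta_0^2=1$ such that $\theta=-\theta_0$ on $\mathfrak t$. We have $\mathfrak a=\mathfrak t^{\theta_0}$ and $W=W_G^{\theta_0}$, where $W_G$ is the Weyl group of $G$.

The character lattice of $T_X$ is the lattice of norms
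$$\Lambda=\{\mu+\theta_0\mu:\mu\in X^\bullet(T)\}.$$
Each $W$-orbit in $\Lambda$ meets the set $\Lambda^+$ of dominant elements exactly once. The set $\Lambda^+$ is stable under $\lambda\mapsto\lambda^*=-w_0\lambda$.

For $\lambda\in\Lambda^+$ put
$$S_\lambda=\mathbb C[\mathfrak t]^{W_{G,\lambda}},\qquad \bar S_\lambda=\mathbb C[\mathfrak a]^{W_\lambda},$$
where the subscripts denote stabilizers. Then $\bar S_\lambda$ is a graded free $\bar S_0$-module of rank $|W\lambda|$. The automorphism $\theta_0$ normalizes the reflection group $W_{G,\lambda}$ and fixes a regular vector. By Springer's theory of regular elements [Sp, §6], it follows that
$$S_\lambda\to\bar S_\lambda\quad\text{is surjective.}\tag{3.1}$$

Let $\check G$ be the dual group and $\mathrm{Gr}$ its affine Grassmannian, with the action of $\mathcal G=\check G(\mathbb C[[t]])$. The involution $\gamma(t)\mapsto\check\theta_0(\gamma(-t))$ of the loop group defines a subgroup $\mathcal G'\subset\mathcal G$ and the twisted affine Grassmannian $\rho:\mathrm{Gr}'\hookrightarrow\mathrm{Gr}$.

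We use the following facts from [Z] and [C, Section 3.1 and Lemma 4.4]. Let $\mathrm{Gr}^\lambda$ be a $\mathcal G$-orbit. Its dimension $d_\lambda$ is even, since $G$ is adjoint. The intersection $O_\lambda=\mathrm{Gr}'\cap\mathrm{Gr}^\lambda$ is empty unless $\lambda\in\Lambda^+$. In that case it is one $\mathcal G'$-orbit, of dimension $d_\lambda/2$, and
$$H^*_{\mathcal G}(\mathrm{Gr}^\lambda)=S_\lambda,\qquad H^*_{\mathcal G'}(O_\lambda)=\bar S_\lambda .$$
Polynomial degree $m$ corresponds throughout to cohomological degree $2m$.

Let $\mathcal C$ be the graded category whose objects are the finite-dimensional $G$-modules, with
$$\mathrm{Hom}_{\mathcal C}(V,V')=\big(\mathbb C[\mathfrak g]\otimes\mathrm{Hom}(V,V')\big)^G .$$
By the derived Satake equivalence [BF], this space is $\mathrm{Ext}^*_{\mathcal G}(\mathrm{IC}_V,\mathrm{IC}_{V'})$. The moment map $T^*X\to\mathfrak g$ makes
$$M(V)=(\mathbb C[T^*X]\otimes V)^G=(\mathbb C[\mathfrak p]\otimes V)^K$$
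a functor from $\mathcal C$ to graded $\bar S_0$-modules. Taking isotypic components in [C, Theorem 4.6(2)] gives the following statement.

**Theorem 3.1** (Chen). *There is an isomorphism of graded functors on $\mathcal C$*
$$M(V)\cong H^*_{\mathcal G'}(\mathrm{Gr}',\rho^!\mathrm{IC}_V).$$

The usual normalizations of derived Satake differ by a Chevalley involution. This does not change the isomorphism class of $X$, so the choice does not matter here.

### 3.2. The Schubert filtration

Enumerate $\Lambda^+$ in order of nondecreasing height.

**Proposition 3.2.** *The functor $M$ has an exhaustive increasing filtration with successive quotients $N_\lambda$, $\lambda\in\Lambda^+$, such that:*

*(1) $N_\lambda(V_\nu)=0$ unless $\lambda\le\nu$ in the dominance order;*

*(2) $N_\lambda(V_\lambda)\cong\bar S_\lambda$ as a graded $\bar S_0$-module;*

*(3) $N_\lambda$ is a graded quotient of $\mathrm{Hom}_{\mathcal C}(V_\lambda,-)$.*

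*Proof.* Let $j_\lambda$ be the inclusion of $\mathrm{Gr}^\lambda$ in $\mathrm{Gr}$, and $\iota_\lambda$ the inclusion of $O_\lambda$ in $\mathrm{Gr}^\lambda$. Define
$$C_\lambda(V)=\mathrm{Ext}^*_{\mathcal G}(j_{\lambda!}\mathbb C[d_\lambda],\mathrm{IC}_V),\qquad N_\lambda(V)=H^*_{\mathcal G'}(O_\lambda,\iota_\lambda^!j_\lambda^!\mathrm{IC}_V).$$

The stalks and costalks of $\mathrm{IC}_V$ lie in even degrees, and so does $S_\lambda$. Hence $j_\lambda^!\mathrm{IC}_V$ is a direct sum of even shifts of the constant sheaf in the equivariant derived category. On such complexes $\iota_\lambda^!=\iota_\lambda^*[-d_\lambda]$. We obtain a graded isomorphism, natural in $V$,
$$N_\lambda(V)\cong\bar S_\lambda\otimes_{S_\lambda}C_\lambda(V).\tag{3.2}$$

In particular $N_\lambda(V)$ lies in even degrees. The long exact sequences for the closed unions of the orbits $O_\lambda$ therefore break into short exact sequences. With Theorem 3.1, this gives the filtration.

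Part (1) holds because of the support of $\mathrm{IC}_{V_\nu}$. Part (2) follows from (3.2) and $C_\lambda(V_\lambda)=S_\lambda$.

For (3), consider the map $j_{\lambda!}\mathbb C[d_\lambda]\to\mathrm{IC}_{V_\lambda}$ and its cone $\mathcal F$. The stalks of $\mathcal F$ are even and the costalks of $\mathrm{IC}_V$ are even. Induction on the strata gives $\mathrm{Ext}^{\mathrm{odd}}_{\mathcal G}(\mathcal F,\mathrm{IC}_V)=0$. Since $C_\lambda(V)$ is even, the map
$$\mathrm{Ext}^*_{\mathcal G}(\mathrm{IC}_{V_\lambda},\mathrm{IC}_V)\to C_\lambda(V)$$
is surjective. By (3.1) and (3.2), so is $C_\lambda(V)\to N_\lambda(V)$. ∎

### 3.3. The Hamiltonian reduction

For covariant functors $N,N'$ on $\mathcal C$, let $N\otimes_{\mathcal C}N'$ be the quotient of $\bigoplus_VN(V)\otimes N'(V^*)$ by the relations
$$\phi n\otimes n'=n\otimes\phi^tn',$$
where $\phi$ is a morphism of $\mathcal C$ and $\phi^t$ is its transpose. This operation is symmetric and right exact, and
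$$\mathrm{Hom}_{\mathcal C}(V,-)\otimes_{\mathcal C}N'=N'(V^*).\tag{3.3}$$

If $N,N'$ are the functors of covariants of equivariant $\mathbb C[\mathfrak g]$-modules $\mathcal N,\mathcal N'$, then $N\otimes_{\mathcal C}N'=(\mathcal N\otimes_{\mathbb C[\mathfrak g]}\mathcal N')^G$. Indeed, this is (3.3) when $\mathcal N$ is free, and the general case follows from a free presentation.

Since $T^*X\times_{\mathfrak g}T^*X=G\times^K\mathcal Z$, we get
$$\mathbb C[\mathcal Z]^K=M\otimes_{\mathcal C}M .\tag{3.4}$$
Explicitly, view $f\in M(V)$ and $f'\in M(V^*)$ as equivariant maps on $\mathfrak p$. Then $f\otimes f'$ is the function
$$(gK,\xi)\mapsto\langle f(\xi),\,gf'(\mathrm{Ad}_g^{-1}\xi)\rangle.\tag{3.5}$$

**Theorem 3.3.** *(1) The restriction map $\mathbb C[\mathcal Z]^K\to\mathbb C[T_X\times\mathfrak a]^W$ is an isomorphism.*

*(2) The map $\mathrm{res}_2$ is an isomorphism.*

*Proof.* (1) Let $\Lambda_n\subset\Lambda^+$ be the set of elements of height at most $n$, and let $M_n\subset M$ be the corresponding step of the filtration. Put
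$$R_n=M_n\otimes_{\mathcal C}M_n,\qquad D_n=\Big(\bigoplus_{\nu\in W\Lambda_n}\mathbb C[\mathfrak a]\,e^\nu\Big)^W\cong\bigoplus_{\lambda\in\Lambda_n}\bar S_\lambda .$$
The module $D_n$ is graded free over $\bar S_0$, of rank $r_n=|W\Lambda_n|$. By (3.4), the map in the theorem is the colimit of maps $R_n\to\mathbb C[T_X\times\mathfrak a]^W$. We show that each $R_n$ maps isomorphically onto $D_n$.

*Upper bound.* By right exactness, $R_n$ has a finite filtration whose subquotients are quotients of the modules $N_\lambda\otimes_{\mathcal C}N_\mu$ with $\lambda,\mu\in\Lambda_n$.

By (3.3) and Proposition 3.2(3), such a module is a quotient both of $N_\mu(V_{\lambda^*})$ and of $N_\lambda(V_{\mu^*})$. By Proposition 3.2(1), it vanishes unless $\mu\le\lambda^*$ and $\lambda\le\mu^*$, that is, unless $\mu=\lambda^*$. In that case it is a quotient of $N_\mu(V_\mu)=\bar S_\mu$.

Lifting generators, we obtain a surjection of graded $\bar S_0$-modules
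$$\bigoplus_{\lambda\in\Lambda_n}\bar S_\lambda\twoheadrightarrow R_n .\tag{3.6}$$

*Lower bound.* By Proposition 3.2, we have $M_n(V_\lambda)=M(V_\lambda)$ for $\lambda\in\Lambda_n$, and $R_n$ is spanned by the images of $M(V_\lambda)\otimes M(V_\lambda^*)$ for these $\lambda$. The restriction of (3.5) to $T_X\times\mathfrak a$ is $\langle f(\xi),tf'(\xi)\rangle$. Hence $R_n$ maps into $D_n$.

Fix a regular $\xi\in\mathfrak a$. Its $K$-orbit is closed, with stabilizer $T^\theta$. So the values $f(\xi)$, for $f\in M(V)$, fill $V^{T^\theta}$.

For $\nu\in W\lambda$, choose $f(\xi)$ and $f'(\xi)$ to be dual extremal vectors of weights $\nu$ and $-\nu$. The resulting function on $T_X$ is $e^{-\nu}$. Thus the values at $\xi$ of the image of $R_n$ span a space of dimension $r_n$, and this image has rank at least $r_n$ over $\bar S_0$.

*Conclusion.* The composite of (3.6) with $R_n\to D_n$ is a map between free modules of rank $r_n$, and its image has rank $r_n$. It is therefore injective. Its source and target have the same Hilbert series, so it is bijective. Since (3.6) is surjective, $R_n\to D_n$ is bijective too.

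(2) Use the coordinates $y\mapsto\exp(y)K$, $y\in\mathfrak p$, on the formal neighborhood of the base point of $X$. For $\xi\in\mathfrak p$, the $\mathfrak k$-component of $\mathrm{Ad}_{\exp(-y)}\xi$ is
$$-\frac{\sinh(\operatorname{ad}y)}{\operatorname{ad}y}\,[y,\xi].$$
The operator in front is invertible on $\mathfrak k$. Hence the formal completion of $\mathcal Z$ at $(K,0)$ is $K$-equivariantly isomorphic to that of $\mathfrak C^2_{\mathfrak p}$ at the origin. Under this isomorphism, $T_X\times\mathfrak a$ corresponds to $\mathfrak a\times\mathfrak a$.

By (1) and Lemma 2.3, $\mathrm{res}_2$ becomes an isomorphism after completion at the origin. It is graded, so it is an isomorphism. ∎

## 4. Abelian ideals and commuting tuples

### 4.1. Counting relations

We return to an arbitrary symmetric pair and to the notation of Section 2.1. Put
$$b_j=\dim(\mathsf B^{j,j})^\Gamma,\qquad c_j=\dim(\mathsf B^{j,j}\otimes\mathfrak k^*)^\Gamma .$$

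**Lemma 4.1.** *If $\mathsf E^{k-1}$ has no nonzero $\mathfrak k$-invariant vector, then $\dim\mathsf A^{k,k}\ge b_k+b_{k-1}-c_{k-1}$.*

*Proof.* Since $\Gamma$ is reductive, there is an exact sequence
$$(\mathsf B^{k-1,k-1}\otimes\mathfrak k^*)^\Gamma\xrightarrow{\ z\ }(\mathsf B^{k,k})^\Gamma\to\mathsf A^{k,k}\to0,\qquad z(p\otimes x^a)=Z^ap .$$

Let $\delta_a$ denote the action of $x_a$ on the first factor of $\mathsf B=\mathsf E\otimes\mathsf E$. By hypothesis, the map
$$\delta:(\mathsf B^{k-1,k-1})^\Gamma\to(\mathsf B^{k-1,k-1}\otimes\mathfrak k^*)^\Gamma,\qquad p\mapsto\sum_a\delta_ap\otimes x^a,$$
is injective. It suffices to show that $z\delta=0$, for then $z$ has rank at most $c_{k-1}-b_{k-1}$.

The $Z^a$ are even, so $\sum_aZ^a\delta_a$ is a derivation of $\mathsf B$. It kills the coordinates of $\psi'$. Up to sign, it sends the coordinates of $\psi$ to those of
$$[\psi,[\psi,\psi']]=\tfrac12[[\psi,\psi],\psi']=0 .$$
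So this derivation vanishes, and $z\delta=0$. ∎

### 4.2. Three minimal cases

Consider the group case, so that $\mathfrak p=\mathfrak k=\mathfrak g$ is simple and $K=G$. We use two classical results.

**Theorem 4.2.** *(1)* (Kostant [Ko1, Ko2]) *We have $\mathsf E^j\cong\bigoplus_IV_{\langle I\rangle}$. Here $I$ runs over the sets of $j$ positive roots whose root spaces span an abelian ideal of the Borel subalgebra, and $\langle I\rangle$ is the sum of the roots in $I$. As $I$ and $j$ vary, these modules are pairwise non-isomorphic.*

*(2)* ([PRV]) *Send $\phi\in\mathrm{Hom}_G(\mathfrak g,\mathrm{End}V_\lambda)$ to the linear form by which $\phi(\mathfrak t)$ acts on the highest weight line. This identifies $\mathrm{Hom}_G(\mathfrak g,\mathrm{End}V_\lambda)$ with the span of the fundamental weights $\omega_i$ such that $\langle\lambda,\alpha_i^\vee\rangle\neq0$. For $\lambda\ne\mu$, the space $\mathrm{Hom}_G(\mathfrak g\otimes V_\lambda,V_\mu)$ is zero unless $\mu-\lambda$ is a root.*

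The abelian ideals in (1) index certain Schubert cells of the affine Grassmannian of $\mathfrak g$, see [Ku].

The Killing form identifies $\mathsf E^j$ with its dual, equivariantly for $\mathrm{Aut}(\mathfrak g)$. So $\mathsf B^{j,j}=\mathrm{End}(\mathsf E^j)$, and $(\mathsf B^{j,j})^G$ has a basis of projectors indexed by the ideals of dimension $j$. Moreover $\mathsf A^{k+1,k-1}=0$, because $\mathsf E^{k+1}$ and $\mathsf E^{k-1}$ have no common constituent.

**Proposition 4.3.** *Let $\mathfrak g$ have type $G_2$, $B_3$ or $D_4$, and let $k=\operatorname{rk}\mathfrak g+1$. Then $\mathsf A^{k,k}\ne0$ for $\Gamma=\mathrm{Aut}(\mathfrak g)$. Consequently $\mathrm{res}_d$ is not injective for $d\ge k$.*

*Proof.* We apply Lemma 4.1 in each case, and then Lemma 2.1. We use Bourbaki's numbering.

*Type $G_2$, $k=3$.* The nonzero abelian ideals are given by the initial segments of the list
$$3\alpha_1+2\alpha_2,\quad 3\alpha_1+\alpha_2,\quad 2\alpha_1+\alpha_2 .$$
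So $\mathsf E^2=V_{3\omega_1}$ and $\mathsf E^3=V_{4\omega_1}$. Thus $b_3=b_2=c_2=1$, and $b_3+b_2-c_2=1$.

*Type $B_3$, $k=4$.* Every abelian ideal of dimension at least two contains $e_1+e_2$ and $e_1+e_3$. The ideals of dimensions three and four are as follows.

| dimension | further roots | weight |
|---|---|---|
| 3 | $e_1$ | $2\omega_1+2\omega_3$ |
| 3 | $e_2+e_3$ | $4\omega_3$ |
| 4 | $e_1,\ e_1-e_3$ | $3\omega_1+\omega_2$ |
| 4 | $e_1,\ e_2+e_3$ | $\omega_1+4\omega_3$ |

The first two weights differ by $e_1-e_2-e_3$, which is not a root. Hence $c_3=2+1=3$, while $b_3=b_4=2$. Thus $b_4+b_3-c_3=1$.

*Type $D_4$, $k=5$.* Here $\Gamma=G\rtimes S_3$. Let $\tilde\alpha$ be the highest root and $\beta=\tilde\alpha-\alpha_2$. For $i\in\{1,3,4\}$ put $\beta_i=\beta-\alpha_i$ and $\gamma_i=\alpha_2+\alpha_i$. Write $\{i,j,l\}=\{1,3,4\}$.

The abelian ideals of dimension four are the three sets $I_i=\{\tilde\alpha,\beta,\beta_j,\beta_l\}$. They form one $S_3$-orbit, so $b_4=1$.

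Those of dimension five are $\{\tilde\alpha,\beta,\beta_1,\beta_3,\beta_4\}$ and the three sets $I_i\cup\{\gamma_i\}$. They form two orbits, so $b_5=2$.

The differences $\langle I_i\rangle-\langle I_j\rangle=\alpha_i-\alpha_j$ are not roots, and $\langle I_1\rangle=3\omega_1+\omega_3+\omega_4$. By Theorem 4.2(2), $c_4$ is the dimension of the subspace of $\mathrm{span}(\omega_1,\omega_3,\omega_4)$ fixed by the transposition of $3$ and $4$. So $c_4=2$, and $b_5+b_4-c_4=1$. ∎

**Corollary 4.4.** *Let $\mathfrak g$ be simple, not of type $A$ or $C$, and let $d\ge d(\mathfrak g)$. Then $\mathfrak C^d_{\mathfrak g}/\!/G$ and $\mathrm{Hom}(\mathbb Z^d,G)/\!/G$ are not reduced.*

*Proof.* In the three minimal types, the kernel of $\mathrm{res}_d$ is nonzero by Proposition 4.3, and it consists of nilpotents. The types $B_n$ and $F_4$ have a Levi subalgebra of type $B_3$. The types $D_n$ and $E_n$ have one of type $D_4$. So Lemma 2.2 gives the first assertion.

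The exponential map equivariantly identifies the formal completion of $\mathfrak C^d_{\mathfrak g}$ at the origin with that of $\mathrm{Hom}(\mathbb Z^d,G)$ at the trivial homomorphism. By Lemma 2.3, the two quotients have the same completed local ring at these points. This ring contains the graded ring $\mathbb C[\mathfrak C^d_{\mathfrak g}]^G$, so it is not reduced. Finally, the completed local rings of a reduced scheme of finite type are reduced. ∎

Together with the known cases of types $A$ and $C$ [V, D, CN2], this proves Theorem 1.3(1).

### 4.3. The Gram determinant

Let $s=(\psi,\psi')\in\mathsf A^{1,1}$. Kumar [Ku] proved, using the cohomology of the affine Grassmannian, that for simple $\mathfrak g$ and $\Gamma=G$ the algebra $\mathsf A$ is generated by $s$.

**Proposition 4.5.** *In the three cases of Proposition 4.3, the determinant $\det((x_i,x_j))_{1\le i,j\le k}$ is a nonzero nilpotent on $\mathfrak C^k_{\mathfrak g}$.*

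*Proof.* By Kumar's theorem and Proposition 4.3, we have $s^k\ne0$.

The $k$-th tensor power of the Killing form generates an $S_{2k}$-submodule of $Q_{2k}^G$. It is a quotient of the permutation module on perfect matchings, in which the representation $(2^k)$ occurs exactly once. Under the two decompositions (2.1), with $d=k$, this constituent gives the line spanned by the Gram determinant and the line spanned by $s^k$, respectively. So one is nonzero if and only if the other is.

The determinant vanishes on $\mathfrak t^k$ because $k>\dim\mathfrak t$. It is therefore nilpotent. ∎

*Remark.* The conjecture of [CDSW], treated case by case in [Wi, EK, CF], says that $s^k\neq0$ exactly when $k$ is less than the dual Coxeter number $h^\vee$. The inequality $h^\vee-1>\operatorname{rk}\mathfrak g$ holds exactly outside types $A$ and $C$. This agrees with the dichotomy in Theorem 1.3.

### 4.4. Variants

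**4.4.1. The Cayley plane.** Let $(G,K)=(F_4,Spin_9)$ and $\Gamma=K$. Then $\dim\mathfrak a=1$ and $\mathfrak p$ is the spin representation. Naming irreducible modules by their dimensions, we have
$$\mathbf{16}\otimes\mathbf{16}=\mathbf1+\mathbf9+\mathbf{36}+\mathbf{84}+\mathbf{126},\qquad \Lambda^2\mathbf{16}=\mathbf{36}+\mathbf{84},\qquad \Lambda^3\mathbf{16}=\mathbf{128}+\mathbf{432}.$$
Since $\mathfrak k=\mathbf{36}$, this gives $b_1=b_2=c_1=1$ and $\mathsf A^{3,1}=0$. By Lemmas 4.1 and 2.1, $\mathrm{res}_2$ is not injective.

**4.4.2. A second proof for $G_2$.** Suppose that $\mathrm{res}_3$ is injective in type $G_2$. Let $Y\subset\mathfrak g^3$ be the set of triples with
$$[x_1,x_2]=x_3,\qquad [x_2,x_3]=x_1,\qquad [x_3,x_1]=x_2 .$$
On $Y$ we have $(x_i,x_j)=p\,\delta_{ij}$, where $p$ is proportional to the Dynkin index of the corresponding homomorphism $\mathfrak{sl}_2\to\mathfrak g$. So $p$ takes five distinct values, corresponding to the indices $0,1,3,4,28$.

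Let $f$ be a homogeneous invariant of degree $n$ on $\mathfrak g^3$ that vanishes on $\mathfrak t^3$. By assumption, $f=\sum([x_i,x_j],f_{ij})$ with equivariant $f_{ij}$ of degree $n-2$. Hence $f$ agrees on $Y$ with an invariant of degree $n-1$.

Every $W$-invariant on $\mathfrak t^3$ of degree less than six is $O_2$-invariant, and so is a polynomial in the $(x_i,x_j)$. By induction on the degree, every invariant of degree at most five on $\mathfrak g^3$ agrees on $Y$ with a polynomial of degree at most two in $p$.

Now take $f$ to be the Gram determinant, which has degree six and equals $p^3$ on $Y$. We find that $p$ satisfies a monic cubic equation on $Y$. This is impossible, since $p$ takes five values.
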